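\documentclass[letter,english]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\QQ}{\overline{\mathbb{Q}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
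\newcommand{\eps}{\varepsilon}

\title{A sharp subspace theorem for manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The subspace theorem for manifolds gives, up to a factor $e^{o(t)}$, the successive minima along almost every diagonal orbit issued from a manifold defined over $\QQ$. We study the distribution of these orbits. We attach to the manifold a reductive $\Q$-group and prove that almost every orbit, suitably renormalized, equidistributes along all its simple factors, except possibly those on which the manifold reduces to one algebraic point. For stable manifolds and generic flows we also obtain the exact Khintchine-type law, the analogue of Lang's conjectural sharpening of Roth's theorem.
\end{abstract}

\section*{Introduction}

Schmidt's subspace theorem \cite{schmidt} says that, as far as exponents are concerned, algebraic numbers behave like almost all numbers. Kleinbock and Margulis \cite{km} showed the same for typical points of a non-degenerate manifold. Breuillard and de Saxc\'e \cite{bs} united the two results: for almost every matrix $L$ on a manifold defined over $\QQ$, the successive minima along a diagonal flow satisfy
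\begin{equation}\label{shape}
\log\lambda_k(a_tL\Z^d)=\Lambda_kt+o(t),
\end{equation}
and the slopes $\Lambda_k$ are determined by rational subspaces.

Much more is expected. Lang \cite{lang} conjectured that the $q^{-\eps}$ in Roth's theorem can be replaced by the power of $\log q$ given by Khintchine's theorem. It is also believed that algebraic numbers of degree at least three have equidistributed geodesics on the modular surface. In this paper we prove statements of both kinds for manifolds defined over $\QQ$. The principle is that the slightest freedom in the manifold makes the relevant slope inequalities strict, in all representations at once. The error term of the subspace theorem is then harmless, and Ratner's theorem can take over.

\bigskip

Let $M=\phi(U)$, where $U$ is a connected open subset of a Euclidean space and $\phi:U\to\GL_d(\R)$ is analytic. ``Almost every'' refers to Lebesgue measure on $U$. We call $M$ \emph{algebraic} if its Zariski closure is defined over $\QQ$. Let $a_t=\diag(e^{A_1t},\dots,e^{A_dt})$ with $\sum A_i=0$, and let $P$ be the group of $p\in\GL_d(\R)$ such that $a_tpa_{-t}$ converges as $t\to+\infty$. We call $M$ \emph{trivial} if it lies in a single coset $PL$. All its orbits are then asymptotic to translates of one another, so that $M$ is in effect a point. Write $\Omega$ for the space of lattices in $\R^d$, and $\Omega_L$ for those of covolume $|\det L|$.

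\begin{theorem}[Equidistribution]\label{dichotomy}
If $M$ is algebraic and non-trivial, exactly one of the following holds.
\begin{enumerate}[(i)]
\item There is a rational vector $v$ in a representation of $\GL_d$, not fixed by $\SL_d$, such that $(a_tLv)_{t\ge0}$ is bounded for every $L\in M$. In this case no orbit $(a_tL\Z^d)_{t\ge0}$, $L\in M$, is dense in $\Omega_L$.
\item For almost every $L\in M$, the orbit $(a_tL\Z^d)_{t\ge0}$ equidistributes in $\Omega_L$ with respect to the Haar measure.
\end{enumerate}
\end{theorem}

No curvature is assumed, the flow is arbitrary, and only rational obstructions occur. The statement is false without algebraicity (\S\ref{limits}).

For a subspace $V$ represented by $\bv$ in an exterior power, put
\[\tau_M(V)=\max_{L\in M}\lim_{t\to+\infty}\frac1t\log\|a_tL\bv\|.\]
We say that $M$ is \emph{semistable}, resp.\ \emph{stable}, if $\tau_M(V)\ge0$, resp.\ $\tau_M(V)>0$, for all proper non-zero rational $V$.

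\begin{theorem}[Lang's conjecture for manifolds]\label{lang}
Let $M$ be algebraic, non-trivial and stable, and assume that the differences $A_i-A_j$, $i\neq j$, are distinct. Let $\psi:[0,\infty)\to(0,\infty)$ be non-increasing. Then the inequality
\[\lambda_1(a_tL\Z^d)\le\psi(t)\]
has arbitrarily large solutions $t$ for almost no or almost every $L\in M$, according as $\int_0^\infty\psi(t)^d\,dt$ converges or diverges.
\end{theorem}

The condition on the flow can be replaced by a condition on the tangent directions of $M$ (Theorem~\ref{rankone}). The latter holds, with any weights, for submanifolds of $\R^n$ and for an algebraic matrix one entry of which is replaced by a variable.

Theorem~\ref{dichotomy} follows from a result that also describes case (i), namely Theorems~\ref{main} and~\ref{graded} below. Informally, once the graded pieces of the lattice have been rescaled, the orbit is asymptotic to an orbit in the homogeneous space of a reductive $\Q$-group $H=R\cdot N$. Along $N$ it equidistributes almost surely. Along $R$ it is the orbit of a single algebraic point. If $R$ is a torus, we obtain a homogeneous limit distribution, and the error in \eqref{shape} is $O(\log t)$. We prove nothing new about the orbit along $R$: that question contains the open conjectures on algebraic numbers recalled above.

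\bigskip

Equidistribution of translates of curves was proved by Shah \cite{shah09} in $\R^n$, and by Yang \cite{yang} for general flows using geometric invariant theory. Solan and Wieser \cite{sw} proved the almost sure version for flows with two eigenvalues. These works exclude unstable subspaces over $\R$, and not only over $\Q$. Degenerate submanifolds and affine subspaces of $\R^n$ were studied for the standard flow, under diophantine conditions, by Shah and Yang \cite{sy24,sy26}. Khintchine-type theorems are known for non-degenerate submanifolds of $\R^n$ \cite{bkm,ber,by,bdy} and for many affine subspaces \cite{huang}.

Our dynamical arguments owe much to these papers. We use Shah's approximation of curves by unipotent orbits and the correlation argument of Chaika and Eskin \cite{ce}. As in \cite{sw}, long visits to singular sets are discarded by non-divergence and Borel--Cantelli. Section~\ref{sec-kh} follows the strategy of \cite{ber,by}. The main new points are the construction of $H$ and the growth estimate of Proposition~\ref{growth}, both of which rest on the subspace theorem.

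Section~\ref{sec-main} constructs $H$ and proves the equidistribution results. Section~\ref{sec-kh} proves Theorem~\ref{lang}, and Section~\ref{sec-app} contains applications.

\section{The main result}\label{sec-main}

\subsection{Dynamical formulation}

We call $M$ \emph{polystable} if it is semistable and $\Q^d$ is a direct sum of subspaces that are minimal among the non-zero rational subspaces with $\tau_M=0$. The general case is reduced to this one in \S\ref{unstable}. For a $\Q$-group $H$, we write $H^+$ for the identity component of $H(\R)$. If $N\le\SL_d$ is a semisimple $\Q$-group, $m_N$ is the invariant probability measure on the closed orbit $N^+\Z^d\subset\Omega$.

\begin{theorem}[Limit distribution]\label{main}
Let $M$ be algebraic and polystable. There is a connected reductive $\Q$-group $H\le\SL_d$ without non-trivial $\Q$-characters, and an almost direct decomposition $H=R\cdot N$ over $\Q$, with the following properties. The group $N$ is semisimple, and is trivial only if $M$ is trivial. Almost every point of $U$ is the center of a ball $B$ on which
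\begin{equation}\label{normal}
a_t\phi(s)=(c(s)+o(1))\,r_tb_th(s)\qquad(t\to+\infty),
\end{equation}
where $c:B\to\GL_d(\R)$ and $h:B\to N^+$ are analytic, and $(r_t)\subset R^+$, $(b_t)\subset N^+$ are one-parameter subgroups. For $f\in C_c(\Omega)$ put
\[D_f(s,t)=f(a_t\phi(s)\Z^d)-\int f(c(s)r_tx)\,dm_N(x).\]
Then for almost every $s\in B$ and all $f$,
\[\lim_{T\to\infty}\frac1T\int_0^TD_f(s,t)\,dt=0.\]
Moreover $\int_BD_f(s,t)\,ds\to0$ as $t\to+\infty$.
\end{theorem}

If $R$ is a torus, then $R^+\Z^d$ is a compact abelian group, and $(r_t\Z^d)$ equidistributes in a closed subgroup of it. In that case almost every orbit equidistributes with respect to a homogeneous probability measure.

\subsection{Filtrations and semistability}

All representations are finite-dimensional, algebraic and defined over $\Q$. If an $\R$-diagonalizable flow acts on $E_\R$, we say that its $e^{ct}$-eigenspace has \emph{weight} $c$, and we write $E^{\le c}$, $E^{<c}$, $E^{>c}$ for the corresponding sums of eigenspaces.

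The \emph{degree} of an increasing filtration $(F^c)_{c\in\R}$ is $\deg F=\sum_cc\dim(F^c/F^{<c})$. It is the sum of the degrees of the filtrations induced on a subspace and on the quotient. If $W\le E_\R$ is represented by $\bw$, then $\|a_t\bw\|\asymp e^{\delta t}$, where $\delta$ is the degree of $(W\cap E^{\le c})_c$. For two filtrations of the same space, $\deg F-\deg F_1=\int(\dim F_1^c-\dim F^c)\,dc$. Hence
\begin{equation}\label{mono}
F^c\subset F_1^c\text{ for all }c\quad\Longrightarrow\quad\deg F\ge\deg F_1,\text{ with equality only if }F=F_1.
\end{equation}

The \emph{Grayson polygon} of $M$ is the lower convex envelope of the points $(\dim V,\tau_M(V))$, $V$ rational. Its vertices come from a flag, the Harder--Narasimhan filtration \cite[\S1.3]{bs}. Our diophantine input is the following theorem, in which $a_t$ need not be unimodular. For a point it is the parametric subspace theorem \cite{schmidt,fw}.

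\begin{known}[{\cite[Theorem 3 and \S1.5]{bs}}]\label{BS}
If $M$ is algebraic, then \eqref{shape} holds for almost every $L\in M$, where $\Lambda_1\le\dots\le\Lambda_d$ are the slopes of the Grayson polygon. In particular $\Lambda_1=\min_{V\ne0}\tau_M(V)/\dim V$.
\end{known}

It implies a version of the tensor product theorem of Faltings and W\"ustholz.

\begin{lemma}\label{tensor}
If $M$ is algebraic and semistable, then $\tau_M(W)\ge0$ for every rational subspace $W$ of every representation of $\GL_d$.
\end{lemma}

\begin{proof}
All slopes vanish. So by Theorem~\ref{BS} and reduction theory, there is $L\in M$ with $a_tL=g_t\gamma_t$, where $\gamma_t\in\GL_d(\Z)$ and $\|g_t^{\pm1}\|\le e^{o(t)}$. The vectors $\gamma_t\bw$ are non-zero and lie in a fixed lattice. Hence $\|a_tL\bw\|\ge e^{-o(t)}$.
\end{proof}

\subsection{The group of a semistable manifold}\label{group}

In this paragraph $M$ is algebraic and semistable, and $\g=\mathfrak{gl}_d(\R)$. A rational vector $v$ in a representation $E$ of $\GL_d$ is called \emph{bounded} if $Lv\in E^{\le0}$ for all $L\in M$.

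\begin{definition}
The group $H$ is the common stabilizer in $\GL_d$ of all bounded vectors.
\end{definition}

By noetherianity, and taking direct sums, $H$ is the stabilizer of a single bounded vector $v\in E$. Since the vectors of $\wedge^d\Q^d$ are bounded, $H\le\SL_d$.

\begin{proposition}[Reduction to $H$]\label{reduction}
Almost every $s_0\in U$ is the center of a ball $B$ on which
\[\phi(s)=p(s)\,g\,h(s),\]
where $p:B\to P$ and $h:B\to H^+$ are analytic, $h(s_0)=1$, $g\in\GL_d(\R)$, and $\hat a_t:=g^{-1}a_tg$ lies in $H^+$.
\end{proposition}

\begin{proof}
For almost every $s_0$, the matrix $L=\phi(s_0)$ attains the maxima defining $\tau_M(\h)$ and $\tau_M(\g v)$. Let $w=Lv\in E^{\le0}$, and let $w_0=\lim a_tw$ be its component of weight $0$. The space $\g w\simeq\g/\Ad(L)\h_\R$ carries two filtrations,
\[\g^{\le c}w\ \subset\ \g w\cap E^{\le c}.\]
By Lemma~\ref{tensor}, the first has degree $-\tau_M(\h)\le0$ and the second has degree $\tau_M(\g v)\ge0$. By \eqref{mono} they coincide.

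Thus every element of $\g w\cap E^{\le c}$ is of the form $Xw$ with $X\in\g^{\le c}$, and its component of weight $c$ is $X_cw_0\in\g w_0$. Summing over $c$ gives $\dim\g w_0\ge\dim\g w$. Now $w_0$ lies in the closure of the orbit $O=\GL_d(\C)v$, whose boundary consists of orbits of smaller dimension. Therefore $w_0\in O(\R)$.

The stabilizer of $w_0$ in $\g$ is invariant under $\Ad a_t$. Choose an invariant complement $\mathfrak m$. The map
\[\mathfrak m^{\le0}\times\mathfrak m^{>0}\to O(\R),\qquad(Y,Z)\mapsto e^Ye^Zw_0,\]
is an analytic chart near $w_0$. If $e^Ye^Zw_0\in E^{\le0}$, then $e^Zw_0-w_0\in E^{\le0}\cap E^{>0}=0$, so $Z=0$. Fix a large $t_1$. For $s$ near $s_0$, the vector $a_{t_1}\phi(s)v$ lies in the chart and in $E^{\le0}$, so it equals $e^{Y(s)}w_0$ with $Y$ analytic.

Put $p(s)=a_{-t_1}e^{Y(s)}$ and $g=p(s_0)^{-1}\phi(s_0)$. Then $gv=w_0$, and both $h(s)=g^{-1}p(s)^{-1}\phi(s)$ and $g^{-1}a_tg$ fix $v$.
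\end{proof}

We shrink $B$ so that all these maps are defined on a larger ball.

\begin{proposition}\label{props}
\begin{enumerate}[(i)]
\item Let $w$ be a rational vector in a representation of $H$. If $(\hat a_th(s)w)_{t\ge0}$ is bounded for every $s$ in some ball, then $H$ fixes $w$.
\item $H$ is connected and has no non-trivial $\Q$-character.
\item A rational subspace $V\le\Q^d$ is $H$-invariant if and only if $\tau_M(V)=0$. If $M$ is polystable, then $H$ is reductive.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Since $\GL_d/H$ is quasi-affine, every representation of $H$ embeds in a representation of $\GL_d$ \cite{bhm}. The embedding may be taken rational, because injectivity is a Zariski open condition on equivariant maps. By Proposition~\ref{reduction} and analyticity, the image of $w$ is a bounded vector.

(ii) Apply (i) to a faithful representation of $H/H^\circ$, and to whichever of a character and its inverse is bounded on $(\hat a_t)_{t\ge0}$.

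(iii) If $\tau_M(V)=0$, then $\bv$ is bounded, hence fixed. If $V$ is invariant, then $\bv$ is fixed by (ii), so $\tau_M(V)=0$ by Proposition~\ref{reduction}. When $M$ is polystable, $\Q^d$ is therefore a faithful semisimple representation of $H$.
\end{proof}

From now on $M$ is polystable. For a $\Q$-simple factor $H_i$ of the derived group of $H$, the subspace $\h_{i,\R}\cap\Ad(L^{-1})\g^{\le0}$ is a rational function of $L$ on the Zariski closure of $M$.

\begin{definition}
The factor $H_i$ is \emph{rigid} if this function is constant, and \emph{mobile} otherwise. Let $N$ be the product of the mobile factors, and $R$ the product of the rigid factors and of the connected center of $H$.
\end{definition}

At $L=\phi(s)$ the subspace in question is $\Ad(h(s)^{-1})\h_i^{\le0}$. The subalgebra $\h_i^{\le0}$ is parabolic, hence self-normalizing, and $\phi(B)$ is Zariski dense in $M$. So $H_i$ is rigid if and only if all the logarithmic derivatives $\partial h\,h^{-1}$ have their $\h_i$-component in $\h_i^{\le0}$.

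It follows that the $R$-component of $h$ takes values in $g^{-1}Pg$. We absorb it into $p$, and assume henceforth that $h(s)\in N^+$. Writing $\hat a_t=r_tb_t$ and $c(s)=\lim a_tp(s)a_{-t}\,g$, we obtain \eqref{normal}, uniformly on $B$. If $N$ is trivial, then $M\subset Pg$ by analyticity.

\subsection{Exponential growth}

The next proposition is the key point. It applies the subspace theorem not to a point of $M$, but to the intersection of the filtrations attached to all the points of $M$.

\begin{proposition}\label{growth}
Let $W$ be a representation of $H$, $W_\Z\subset W_\Q$ a lattice, and $J$ a ball in the domain of $h$. There is $\eta>0$ such that for all $t\ge0$ and all $w\in W_\Z$ not fixed by $N$,
\[\sup_{s\in J}\|\hat a_th(s)w\|\ge\eta e^{\eta t}.\]
\end{proposition}

\begin{proof}
Projecting to a summand, we may assume that $W$ is irreducible over $\Q$ and that $N$ acts non-trivially on it. Embed $W$ in a representation $E$ of $\GL_d$, and put
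\[F_s^c=h(s)^{-1}W^{\le c}=\{w\in W_\R\ ;\ \phi(s)w\in E^{\le c}\},\qquad F^c=\bigcap_{s\in J}F_s^c.\]
Then $F^c$ is the set of $w$ such that $Lw\in E^{\le c}_\C$ for all $L$ in the Zariski closure of $M$. So $F^c$ is defined over $\QQ\cap\R$.

We claim that $\deg(F|_V)>0$ for every non-zero rational $V\le W$.

If $V\neq W$, then $V$ is not $H$-invariant. By Proposition~\ref{props}(i), applied to $\bv$, we have $\deg(F_s|_V)>0$ for some $s\in J$. The claim follows from \eqref{mono}.

If $V=W$, then $\deg F_s=0$ by Proposition~\ref{props}(ii). By \eqref{mono}, the claim holds unless $F_s=F$ for all $s\in J$. In that case the logarithmic derivatives of $h$ preserve each $W^{\le c}$, so their components of positive weight act trivially on $W$. The kernel of the action of $\h$ is a rational ideal. It would then contain every mobile factor, contrary to our assumption. This proves the claim.

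Choose a basis $(e_j)$ of $W_\R$ with algebraic coordinates and real numbers $c_j$ such that $F^c$ is spanned by the $e_j$ with $c_j\le c$. Let $(\ell_j)$ be the dual basis. For the single matrix with rows $\ell_j$ and the flow $\diag(e^{c_jt})$, the expansion rate of $V$ is $\deg(F|_V)$. By the claim the first slope is positive, and Theorem~\ref{BS} gives $\eta>0$ such that
\[\max_je^{c_jt}|\ell_j(w)|\ge\eta e^{\eta t}\qquad(t\ge0,\ w\in W_\Z\setminus\{0\}).\]
Finally, the seminorm $w\mapsto\sup_{s\in J}\dist(h(s)w,W^{<c_j})$ has kernel $F^{<c_j}$, on which $\ell_j$ vanishes. Hence
\[e^{c_jt}|\ell_j(w)|\ll e^{c_jt}\sup_{s\in J}\dist(h(s)w,W^{<c_j})\ll\sup_{s\in J}\|\hat a_th(s)w\|.\qedhere\]
\end{proof}

\subsection{Dynamics of diagonal and unipotent flows}

We use quantitative non-divergence in the following form.

\begin{known}[{\cite[Proposition 3.4 and Theorem 5.2]{km}}]\label{KM}
Let $\mathcal F$ be a finite-dimensional space of functions analytic near $\overline B$, and let $D\le D'$. There are $C,\alpha>0$ such that the following holds for all sufficiently small balls $J$ centered in $\overline B$, all $\rho\in(0,1]$ and all $\eps>0$. Let $\Phi$ be a $D'\times D$ matrix with entries in $\mathcal F$, everywhere of rank $D$. If $\sup_J\|\Phi(s)\bw\|\ge\rho$ for all non-zero decomposable $\bw\in\wedge^*\Z^D$, then
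\[|\{s\in J\ ;\ \lambda_1(\Phi(s)\Z^D)\le\eps\}|\le C(\eps/\rho)^\alpha|J|.\]
\end{known}

The case $D'>D$ reduces to that of square matrices on replacing $\Phi$ by $(\Phi^{\mathsf T}\Phi)^{1/2}$, which changes no norm.

In the next two lemmas $\theta$ is a map to $\GL_D(\R)$, analytic near $\overline B$, and $(\beta_t)$ is an $\R$-diagonalizable flow in $\SL_D(\R)$. Consider the following condition: for every ball $J$ there is $\eta>0$ such that
\begin{equation}\label{E}\tag{E}
\sup_{s\in J}\|\beta_t\theta(s)\bw\|\ge\eta e^{\eta t}
\end{equation}
for all $t\ge0$ and all non-zero decomposable $\bw\in\wedge^k\Z^D$ with $0<k<D$.

\begin{lemma}\label{thin}
Assume \eqref{E}, and let $X$ be a $D\times D$ matrix of functions analytic near $\overline B$, not all zero. There is $\kappa>0$ such that for $1\le T\le e^t$, and for $s\in B$ outside a set of measure $O(T^{-\kappa})$, every non-zero $w\in\beta_t\theta(s)\Z^D$ satisfies
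\[\|w\|+T\|X(s)w\|>T^\kappa.\]
\end{lemma}

\begin{proof}
Cover $\overline B$ by finitely many small balls $J$. Let $\Phi(s)$ be $\beta_t\theta(s)$ followed by the map $w\mapsto(w,TX(s)w)$. If $0<k<D$, then $\|\Phi(s)\bw\|\ge\|\beta_t\theta(s)\bw\|$. If $k=D$, then
\[\|\Phi(s)\bw\|\gg\det\big(1+T^2X(s)^{\mathsf T}X(s)\big)^{1/2}\ge T\|X(s)\|.\]
So $\sup_J\|\Phi(s)\bw\|\gg T^\eta$ in all cases, for some $\eta>0$. Apply Theorem~\ref{KM} to $T^{-\eta/D}\Phi$ with $\eps=T^{-\eta/2D}$.
\end{proof}

\begin{lemma}\label{unip}
Let $\partial$ be the derivative in a direction $\xi$. Suppose that $\partial\theta\,\theta^{-1}$ takes values in $\mathfrak{gl}_D^{\le\chi}$, where $\chi>0$, and let $X(s)$ be its component of weight $\chi$. Then as $t\to+\infty$, uniformly for $s\in B$ and $|r|\le e^{\sqrt t}$,
\[\beta_t\theta(s+re^{-\chi t}\xi)=(1+o(1))\,e^{rX(s)}\beta_t\theta(s).\]
\end{lemma}

\begin{proof}
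Let $X=X(s)$, and write the left-hand side as $y(r)\beta_t\theta(s)$. Then $y(0)=1$, and for some $\eps>0$,
\[y'y^{-1}=e^{-\chi t}\Ad(\beta_t)\big(\partial\theta\,\theta^{-1}\big)(s+re^{-\chi t}\xi)=X+O(e^{-\eps t}).\]
Since $X$ is nilpotent, $\|e^{\pm rX}\|\le e^{O(\sqrt t)}$. So $z=e^{-rX}y$ satisfies $z'z^{-1}=O(e^{-\eps t/2})$, whence $z=1+O(e^{-\eps t/3})$. Thus $ye^{-rX}=e^{rX}ze^{-rX}=1+o(1)$.
\end{proof}

The last ingredient is Ratner's measure classification \cite{ratner} combined with the linearization of Dani and Margulis \cite{dm}. For the statement below see \cite[Theorem 2.2]{ms} and \cite[Theorem 4.1]{shah96}; the rationality of $\mathfrak f$ is \cite[Proposition 3.2]{shah91}.

\begin{known}\label{ratner}
Let $S$ be a connected semisimple $\Q$-group, $\Gamma$ an arithmetic lattice in $S^+$, and $X\in\s_\R$ a non-zero nilpotent element. Suppose that $T_n\to\infty$, and that the uniform probability measures on $\{e^{rX}g_n\Gamma\ ;\ 0\le r\le T_n\}$ converge to a probability measure other than the Haar measure. Then there are a proper rational subalgebra $\mathfrak f\subset\s$, represented by $\mathbf f\in\wedge^*\s$, and elements $\gamma_n\in\Gamma$, such that $\mathfrak f_\R$ contains a conjugate of $X$ and $\sup_{0\le r\le T_n}\|e^{rX}g_n\gamma_n\mathbf f\|$ is bounded.
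\end{known}

\subsection{Proof of Theorems \ref{main} and \ref{dichotomy}}

\begin{proof}[Proof of Theorem \ref{main}]
By \S\ref{group}, only the two limits remain to be proved. Let $N_1,\dots,N_l$ be the mobile factors, $Y_i=N_i^+\Z^d$, $Y=\prod_{i\ge1}Y_i$ and $Y_0=R^+\Z^d$. Multiplication induces a finite covering of the closed orbit $H^+\Z^d$ by $Y_0\times Y$, hence a proper map $Y_0\times Y\to\Omega$. We lift $h$ and $b_t$ to $\prod N_i^+$, and write $y_t(s)$ for the image of $b_th(s)$ in $Y$.

Let $\chi_i>0$ be the largest weight that occurs in the $\n_i$-component of a logarithmic derivative of $h$. Choose a direction $\xi$ outside finitely many proper subspaces, so that for every $i$ the weight $\chi_i$ component $X_i(s)\in\n_{i,\R}$ of $\partial h\,h^{-1}$ is not identically zero.

Consider first a function $\varphi=\prod_{i\in I}\varphi_i$ on $Y$, where $I\ne\emptyset$ and each $\varphi_i\in C_c^\infty(Y_i)+\R$ has mean zero. Let $\chi=\max_{i\in I}\chi_i$ and $I'=\{i\in I\ ;\ \chi_i=\chi\}$. Let $S=\prod_{i\in I'}N_i$ and $X=\sum_{i\in I'}X_i$. Put
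\[F_t(s)=\varphi(y_t(s)),\qquad\overline F_t(s)=\frac1{\ell_t}\int_0^{\ell_t}F_t(s+r\xi)\,dr,\qquad\ell_t=e^{\sqrt t-\chi t}.\]

\noindent\underline{First claim:} if $t_n\ge n$, then $\overline F_{t_n}(s)\to0$ for almost every $s\in B$.

\smallskip
Let $W$ be a non-trivial irreducible summand of $\wedge^*\s$. The group $H$ acts on $W$ through the adjoint group of $S$. No proper non-zero rational subspace of $W$ is $N$-invariant, so \eqref{E} holds for the action of $b_th(s)$ on $W$, by Proposition~\ref{growth}. The kernel of $\s$ on $W$ is a proper rational ideal, so $X$ does not act as zero.

Apply Lemma~\ref{thin} with $T_n=e^{\sqrt{t_n}}$, and the Borel--Cantelli lemma. Since $e^{rX}w$ is a polynomial of bounded degree in $r$, we have $\|w\|+T\|Xw\|\ll\sup_{0\le r\le T}\|e^{rX}w\|$. We conclude that for almost every $s$,
\begin{equation}\label{far}
\inf_w\sup_{0\le r\le T_n}\|e^{rX(s)}b_{t_n}h(s)w\|\longrightarrow\infty,
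\end{equation}
the infimum being over the vectors of $\wedge^*\s_\Z$ not fixed by $S$. Fix such an $s$, for which moreover no $X_i(s)$ vanishes.

Let $\nu_n$ be the uniform probability measure on the projection to $\prod_{I'}Y_i$ of the segment $e^{rX(s)}y_{t_n}(s)$, $0\le r\le T_n$. By \eqref{far}, Theorem~\ref{KM} applies with a fixed $\rho$ to the polynomial maps $r\mapsto\Ad(e^{rT_nX(s)}b_{t_n}h(s))|_{\s}$ on $[0,1]$. By Mahler's criterion, $(\nu_n)$ is tight.

Suppose that a limit of $(\nu_n)$ is not the Haar measure. By \eqref{far}, the vector $\mathbf f$ of Theorem~\ref{ratner} is fixed by $S$. So $\mathfrak f$ is a proper rational ideal whose real span contains $X(s)$, which is impossible. Hence $\int\prod_{I'}\varphi_i\,d\nu_n\to0$. By Lemma~\ref{unip}, applied to the factors indexed by $I$,
\[\overline F_{t_n}(s)=\prod_{i\in I\setminus I'}\varphi_i(y_{t_n}(s))\cdot\int\prod_{i\in I'}\varphi_i\,d\nu_n+o(1).\]
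This proves the first claim.

\medskip
\noindent\underline{Second claim:} $\int_JF_t\to0$ for every ball $J\subset B$. For every bounded sequence $(\omega_n)$, we have $\frac1K\sum_{n\le K}\omega_nF_n(s)\to0$ for almost every $s$.

\smallskip
The difference $G_t=F_t-\overline F_t$ equals $\partial\Psi_t$, where
\[\Psi_t(s)=-\int_0^{\ell_t}(1-r/\ell_t)F_t(s+r\xi)\,dr=O(\ell_t).\]
So $\int_JG_t\to0$, and the first assertion follows from the first claim by dominated convergence.

Next, $|\partial G_m|\ll e^{\chi m}$. Integrating by parts, we get for $m\le n$
\[\Big|\int_BG_mG_n\Big|\ll\min\big(1,e^{\sqrt n-\chi(n-m)}\big).\]
Therefore $\int_B|\frac1K\sum_{n\le K}\omega_nG_n|^2\ll K^{-1/2}$. These averages thus tend to $0$ almost everywhere along the cubes $K=j^3$, and then along all $K$, because their terms are bounded. Together with the first claim, this proves the second.

\medskip
Take $\omega_n=\varphi_0(r_n\Z^d)$ with $\varphi_0\in C_c(Y_0)$, and let all the test functions run through countable dense families. By the Stone--Weierstrass theorem, for almost every $s$ and every $F\in C_c(Y_0\times Y)$,
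\[\frac1K\sum_{n\le K}\Big(F(r_n\Z^d,y_n(s))-\int_YF(r_n\Z^d,y)\,dy\Big)\longrightarrow0.\]
Apply this to the pull-back of $x\mapsto\int_0^1f(c(s)\hat a_ux)\,du$. In view of \eqref{normal}, this gives the first limit. The second follows in the same way from $\int_JF_t\to0$, on exhausting $B$ by disjoint balls on which $c$ is almost constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
Suppose that there is no vector as in (i). Then $M$ is stable, as one sees in the exterior powers, and $H=\SL_d$. Since $M$ is non-trivial, $N=\SL_d$, and Theorem~\ref{main} gives (ii).

Conversely, let $v$ be as in (i), let $L\in M$, and put $w_0=\lim a_tLv$. Suppose that $a_{t_n}L\gamma_n\to g$ with $t_n\to\infty$ and $\gamma_n\in\GL_d(\Z)$. Then $\gamma_n^{-1}v\to g^{-1}w_0$, so $g^{-1}w_0$ lies in the discrete set $\GL_d(\Z)v$. This confines $g$ to countably many cosets of algebraic subgroups not containing $\SL_d$. So the closure of the orbit has measure zero in $\Omega_L$.
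\end{proof}

\subsection{Arbitrary algebraic manifolds}\label{unstable}

Now let $M$ be any algebraic manifold. Refine the Harder--Narasimhan filtration to a maximal chain $0=V_0<\dots<V_l=\Q^d$ of rational subspaces whose points $(\dim V_i,\tau_M(V_i))$ lie on the Grayson polygon. Let $\sigma_i$ be the slope between $V_{i-1}$ and $V_i$, and $\pi_i$ the orthogonal projection with kernel $a_tLV_{i-1,\R}$. The \emph{renormalized lattice} is
\[\gr_t(L)=\bigoplus_ie^{-\sigma_it}\,\pi_i\big(a_tL(V_i\cap\Z^d)\big)\in\Omega.\]

\begin{theorem}\label{graded}
Near almost every point of $U$ there is an analytic map $\phi'$, whose image is algebraic and polystable for a unimodular diagonal flow $a'_t$, such that
\[\gr_t(\phi(s))=(c'(s)+o(1))\,a'_t\phi'(s)\Z^d\]
with $c'$ continuous and invertible. Thus Theorem~\ref{main} describes the distribution of $\gr_t(L)$. If the resulting group $R$ is a torus, then for almost every $L\in M$ and all $k$,
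\[\log\lambda_k(a_tL\Z^d)=\Lambda_kt+O(\log t).\]
\end{theorem}

\begin{proof}
After permuting coordinates and changing the basis of $\Z^d$, we may assume that $A_1\ge\dots\ge A_d$ and that each $V_i$ is spanned by the first few basis vectors. The Zariski closure of $M$ is irreducible, so a dense open part of it lies in one Bruhat cell. There we have $L=u(L)\,w\,b(L)$, where $u$ is lower triangular, $w$ is a permutation matrix, $b$ is upper triangular, and $u,b$ are regular maps defined over $\Q$. Then
\[a_tL=(a_tu(L)a_{-t}w)\cdot(w^{-1}a_tw)\,b(L),\]
and the first factor converges in $\GL_d(\R)$.

Let $\phi'$ be the block-diagonal part of $b\circ\phi$. Let $a'_t$ be $w^{-1}a_tw$ with its $i$-th block multiplied by $e^{-\sigma_it}$. The formula for $\gr_t$ follows. The image of $\phi'$ is algebraic, and its Zariski closure does not depend on the neighborhood considered.

For $V_{i-1}\le W\le V_i$, the expansion rate of $W/V_{i-1}$ in the $i$-th block is
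\[\tau_M(W)-\tau_M(V_{i-1})-\sigma_i\dim(W/V_{i-1}).\]
It vanishes for $W=V_i$, and by maximality of the chain it is positive for $V_{i-1}<W<V_i$. The covolume of a sublattice is at least the product of the covolumes of its graded pieces. So $\phi'$ is polystable.

Suppose that $R$ is a torus. Then $R^+\Z^d$ is compact, so $\|r_t\bw\|\gg1$ for all non-zero $\bw\in\wedge^*\Z^d$. Use this for the vectors fixed by $N$, and Proposition~\ref{growth} for the others. We see that Theorem~\ref{KM} applies to $a'_t\phi'$ with a fixed $\rho$. By Borel--Cantelli, $\lambda_1(\gr_t(L))\gg t^{-C}$ for almost every $L$.

By the same inequality on covolumes and Minkowski's theorems,
\[\sum_{j\le k}\log\lambda_j(a_tL\Z^d)\ge t\sum_{j\le k}\Lambda_j-O(\log t).\]
The reverse inequality holds up to $O(1)$ when $k=\dim V_i$, and hence for all $k$ by convexity.
\end{proof}

\section{A Khintchine-type theorem}\label{sec-kh}

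\begin{definition}
We say that $M$ has a \emph{rank one direction} if there are a direction $\xi$ and $\chi>0$ such that $\partial\phi\,\phi^{-1}$ takes values in $\g^{\le\chi}$, and its component $X(s)$ of weight $\chi$ has rank one for almost every $s$.
\end{definition}

If $M$ is non-trivial, some logarithmic derivative of $\phi$ has a non-zero component of positive weight. If the $A_i-A_j$ are distinct, each positive weight space is spanned by an elementary matrix. So Theorem~\ref{lang} is a special case of the following.

\begin{theorem}\label{rankone}
The conclusion of Theorem~\ref{lang} holds for any flow $a_t$, provided that $M$ is algebraic, stable, and has a rank one direction.
\end{theorem}

\subsection{Preliminaries}

We work on a ball $B$ as in Theorem~\ref{main}, such that $X$ has rank one near $\overline B$.

\begin{lemma}\label{standard}
Condition \eqref{E} holds for $a_t\phi(s)$ and for its inverse transpose.
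\end{lemma}

\begin{proof}
We have $\partial\phi\,\phi^{-1}=\partial p\,p^{-1}+\Ad(pg)(\partial h\,h^{-1})$. Taking components of weight $\chi$ shows that $X(s)\in\Ad(c(s))\n_\R$. So $\n_\R$ contains a matrix of rank one.

By stability and Proposition~\ref{props}(iii), $\Q^d$ is irreducible under $H$. As $R$ commutes with $N$, it is a sum of $k$ copies of one irreducible $N$-module. The rank of every element of $\n_\R$ is then divisible by $k$, so $k=1$. Thus no proper non-zero rational subspace is $N$-invariant, and Proposition~\ref{growth} gives \eqref{E}. The dual statement follows by passing to orthogonal complements.
\end{proof}

The matrix $X(s)$ is nilpotent of rank one. Shrinking $B$, choose an analytic $k(s)\in\GL_d(\R)$ conjugating it to the elementary matrix $E_{12}$. Put $\Delta_t(s)=k(s)a_t\phi(s)\Z^d$ and $u(r)w=w+rw_2e_1$. The first minimum of $\Delta_t(s)$ is comparable to that of $a_t\phi(s)\Z^d$, and by Lemma~\ref{unip},
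\begin{equation}\label{shear}
\Delta_t(s+re^{-\chi t}\xi)=(1+o(1))\,u(r)\Delta_t(s)\qquad(|r|\le e^{\sqrt t}).
\end{equation}

\subsection{The convergence case}

Let $B'$ be a smaller concentric ball. We show that for $t$ large and $1/t\le\eps\le1$,
\begin{equation}\label{upper}
|\{s\in B'\ ;\ \lambda_1(\Delta_t(s))\le\eps\}|\ll\eps^d.
\end{equation}
The convergence case follows by Borel--Cantelli, on taking $t=n$ and $\eps=\max(C\psi(n),1/n)$ with $C$ a large constant.

Let $T=e^{\sqrt t}$. Apply Lemma~\ref{thin} to the lattice with $X$, and to its dual with $X^{\mathsf T}$. We get $\kappa\in(0,1)$ such that, for $s\in B$ outside a set of measure $O(T^{-\kappa^2})=O(\eps^d)$, the lattice $\Delta=\Delta_t(s)$ has the following properties.
\begin{enumerate}[(a)]
\item Every non-zero $w\in\Delta$ satisfies $\|w\|+T|w_2|>T^\kappa$.
\item For every power of two $Q\in[T^\kappa/4,4T]$, every non-zero $w^*$ in the dual lattice satisfies $\|w^*\|+Q|w_1^*|>Q^\kappa$.
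\end{enumerate}
By (b) and Mahler's duality theorem, a bounded dilate of the box with sides $(Q^{1-\kappa},Q^{-\kappa},\dots,Q^{-\kappa})$ contains a fundamental domain for $\Delta$. So the number of points of $\Delta$ in any box with larger sides is at most a constant times its volume.

Suppose that $w\in\Delta$ is non-zero and that $\|u(r)w\|\le2\eps$ for some $r\in[0,T]$. Then $|w_j|\le2\eps$ for $j\ge2$, and $|w_1|\le2+T|w_2|$. By (a), $T|w_2|\ge T^\kappa/4$. Let $Q$ be the power of two with $Q/2<T|w_2|\le Q$, so that $T^\kappa/4\le Q\le4\eps T$.

The set of $r$ for which $\|u(r)w\|\le2\eps$ has length $O(\eps T/Q)$. Since $\eps\ge Q^{-\kappa}$, the number of vectors $w$ with a given $Q$ is $O\big(Q(Q/T+Q^{-\kappa})\eps^{d-2}\big)$. Therefore
\[\frac1T|\{r\in[0,T]\ ;\ \lambda_1(u(r)\Delta)\le2\eps\}|\ll\eps^{d-1}\sum_Q\Big(\frac QT+Q^{-\kappa}\Big)\ll\eps^d.\]
Integrating over $s\in B$ and using \eqref{shear} gives \eqref{upper}.

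\subsection{The divergence case}

Let $\eps_n=\max(\eta\psi(n),1/n)\le1$, where $\eta>0$ is a small constant, and let
\[g_n=\diag(\eps_n^{d-1},\eps_n^{-1},\dots,\eps_n^{-1}).\]
Fix a small ball $J\subset B'$. Below, $n$ is large in terms of $J$, but the constants depend neither on $J$ nor on $\eta$.

We have $\det g_n=1$ and $\|g_n^{-1}\|\le n^d$. So by Lemma~\ref{standard}, Theorem~\ref{KM} applies to $g_nk(s)a_n\phi(s)$ with a fixed $\rho$. Hence for at least half of the $s\in J$, the lattice $g_n\Delta_n(s)$ lies in a fixed compact set, and has covering radius at most a constant $K$.

For such an $s$, taking a point near $2Ke_2$ yields $w\in\Delta_n(s)$ with
\[|w_1|\le K\eps_n^{1-d},\qquad K\eps_n\le w_2\le3K\eps_n,\qquad|w_j|\le K\eps_n\quad(j\ge3).\]
Let $r_0=-w_1/w_2$, so that $|r_0|\le\eps_n^{-d}$. For $|r-r_0|\le1$ we have $\|u(r)w\|\ll\eps_n$. By \eqref{shear}, the corresponding points $s+re^{-\chi n}\xi$ lie in the open set $O_n=\{\lambda_1(\Delta_n)<C\eps_n\}$, for a suitable constant $C$.

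Cut each line parallel to $\xi$ into consecutive short intervals of length $e^{-\chi n}$, starting from a fixed hyperplane. Group these into blocks of $\lceil\eps_n^{-d}\rceil$. In each block select the first short interval contained in $O_n$, if there is one, and let $E_n$ be the union of the selected intervals. Every $s$ as above lies within two blocks of a selected interval, so
\[|E_n\cap J|\gg\eps_n^d|J|.\]
Each block contains at most one selected interval, so for large $m\le n$,
\[|E_m\cap E_n\cap J|\ll\eps_m^d\big(\eps_n^d+e^{-\chi(n-m)}\big)|J|.\]
Since $\sum\eps_n^d=\infty$, the second moment form of the Borel--Cantelli lemma gives $|J\cap\limsup E_n|\gg|J|$. By Lebesgue's density theorem, almost every $s\in B'$ lies in infinitely many $O_n$.

By the convergence case, almost every $s$ satisfies $\lambda_1(\Delta_n(s))<C/n$ only finitely often. So $\lambda_1(\Delta_n(s))<C\eta\psi(n)$ infinitely often. For $\eta$ small enough this proves Theorem~\ref{rankone}.\qed

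\section{Examples and applications}\label{sec-app}

\subsection{Algebraic linear forms after one shear}

Lang's conjecture becomes a theorem as soon as one generic parameter is introduced.

\begin{corollary}
Let $L_1,\dots,L_d$ be the rows of a real algebraic matrix that is stable for $a_t$, and let $A_i>A_j$. Replace $L_i$ by $L_i+sL_j$. Then for almost every $s\in\R$, the system
\[|L_k(x)|\le t^{-\gamma}e^{-A_kt}\qquad(1\le k\le d)\]
has a non-zero solution $x\in\Z^d$ for arbitrarily large $t$ if and only if $\gamma\le1/d$.
\end{corollary}

\begin{proof}
The line $(1+sE_{ij})L$ is algebraic and has a rank one direction. It is stable because it contains $L$. Apply Theorem~\ref{rankone}.
\end{proof}

\subsection{Submanifolds of matrices}

Let $M$ be a connected analytic manifold of $m\times n$ matrices, algebraic and of positive dimension. Let $d=m+n$ and
\[L_Y=\begin{pmatrix}I_m&Y\\0&I_n\end{pmatrix},\qquad a_t=\diag(e^{\alpha_1t},\dots,e^{\alpha_mt},e^{-\beta_1t},\dots,e^{-\beta_nt}),\]
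with positive weights satisfying $\sum\alpha_i=\sum\beta_j=1$. We identify $M$ with its image under $Y\mapsto L_Y$, which is non-trivial.

\begin{corollary}[Khintchine--Groshev theorem]\label{kg}
Suppose that $M$ is stable, and that either $\min(m,n)=1$ or the $mn$ numbers $\alpha_i+\beta_j$ are distinct. Let $\psi$ be positive and non-increasing. Then the system
\[|Y_iq+p_i|\le\psi(t)e^{-\alpha_it},\qquad|q_j|\le\psi(t)e^{\beta_jt}\]
has a non-zero integer solution for arbitrarily large $t$, for almost no or almost every $Y\in M$, according as $\int\psi^d$ converges or diverges.
\end{corollary}

\begin{proof}
The logarithmic derivative of $L_Y$ is the block $\partial Y$. Under either assumption, its component of highest weight has rank one.
\end{proof}

In case (ii) of Theorem~\ref{dichotomy}, almost no point of $M$ is badly approximable or Dirichlet improvable. For equal weights and coprime dimensions the criterion becomes explicit. Let $K_Y$ be the kernel of the map $(p,q)\mapsto p+Yq$.

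\begin{corollary}\label{coprime}
Take $\alpha_i=1/m$ and $\beta_j=1/n$, and suppose that $\gcd(m,n)=1$. Almost every $Y\in M$ has an orbit that equidistributes in $\SL_d(\R)/\SL_d(\Z)$ if and only if the following two conditions hold.
\begin{enumerate}[(i)]
\item For every proper non-zero rational subspace $V$, there is $Y\in M$ with $\dim(V_\R\cap K_Y)<\frac nd\dim V$.
\item Every rational $d\times d$ matrix that preserves all the $K_Y$, $Y\in M$, is scalar.
\end{enumerate}
\end{corollary}

\begin{proof}
Condition (i) is stability, and (ii) says that the bounded vectors of the adjoint representation are scalar. Both are necessary by Theorem~\ref{dichotomy}.

If they hold, then $H$ is connected and reductive, and its commutant consists of scalars. The group generated by $H$ and the scalars contains a cocharacter with weights $1$ and $0$, of coprime multiplicities $m$ and $n$. By a theorem of Serre \cite[Proposition~5]{serre}, a connected reductive subgroup of $\GL_d$ with these two properties is $\GL_d$. So $H=\SL_d$.
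\end{proof}

\subsection{Submanifolds of $\R^n$}

\begin{corollary}
Let $M\subset\R^n$ be a connected analytic manifold of positive dimension, algebraic and contained in no rational affine hyperplane. View its points as row matrices or as column matrices. Then the conclusion of Corollary~\ref{kg} holds for all weights. For equal weights, almost every orbit equidistributes with respect to a homogeneous probability measure.
\end{corollary}

\begin{proof}
Stability is preserved by duality, so it is enough to check it for rows. The form $p+Yq$ does not vanish identically on a proper non-zero rational subspace $V$. So $\tau_M(V)$ is $1$ minus a sum of at most $n-1$ of the $\beta_j$, which is positive.

By Proposition~\ref{props}(i), the flow $\hat a_t$ acts non-trivially on the Lie algebra of each $\Q$-simple factor of $H$. So each contains real vectors of positive and of negative weight. For equal weights, two non-zero elements of $\g$ with weights of opposite signs are an off-diagonal row and an off-diagonal column, and these never commute. Hence $H$ has at most one simple factor. As $N$ is non-trivial, $R$ is a torus, and Theorem~\ref{main} applies.
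\end{proof}

For example, let $1,\theta_2,\dots,\theta_n$ be real algebraic numbers, linearly independent over $\Q$, and let $M$ be the line $(s,\theta_2,\dots,\theta_n)$. A rational matrix that has all the $(1,s,\theta_2,\dots,\theta_n)$ as eigenvectors is scalar on their span. The eigenvalue is rational, because this span contains a rational vector, and so the matrix is scalar. By Corollary~\ref{coprime}, the limit is the Haar measure.

\subsection{The limits of the method}\label{limits}

Theorem~\ref{dichotomy} fails without algebraicity. Let $M$ be the line of row matrices $(s,\theta)$, where $\theta$ is a Liouville number. As $\theta$ is transcendental, a rational vector that is bounded along $M$ is bounded along all of $\R^2$, and so is fixed by $\SL_3$. But if $|q\theta+p|<q^{-k}$, the vector $(p,0,q)$ keeps every orbit in the cusp for $3\log q\le t\le(k-1)\log q$, for the flow with equal weights. So no orbit equidistributes.

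Finally, rigid factors do occur. Let $d=2$ and $M=\{L_\theta\}$, with $\theta$ algebraic of degree at least three. Then $H=R=\SL_2$, and equidistribution along $R$ would imply that $\theta$ has unbounded partial quotients. This remains open, and we do not know whether Theorem~\ref{rankone} extends to all algebraic manifolds with $N=\SL_d$.

\end{document}
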